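\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{boxedminipage}

\newcommand{\exc}{\mathrm{exc}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\mc}{\mathcal}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claimN}{Claim}

\title{Hitting and Fractionally Harvesting All Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
An \emph{$H$-model} in a graph $G$ is a subgraph that has $H$ as a minor. Let $\tau$ be the fewest vertices meeting all $H$-models, let $\nu$ be the largest number of disjoint $H$-models, and let $\nu^*$ be the fractional packing number. When $H$ is not planar, no function of $\nu$ bounds $\tau$. We prove that $\tau=\mc{O}(\nu^*\log(\nu+2))$ for every fixed graph $H$. Thus all minors have the fractional Erd\H{o}s--P\'osa property with bound $\mc{O}(k\log k)$, and the integrality gap of hitting $H$-models is $\mc{O}(\log t)$ on $K_t$-minor-free graphs. Both bounds are tight whenever $H$ contains a cycle. They also hold for subdivisions, and the first holds for immersions. The proofs rest on a low-diameter decomposition theorem for systems of disjoint paths.

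\vspace{0.25cm}\noindent\textbf{Keywords:} Hitting and packing; graph minors; Erd\H{o}s--P\'osa property; integrality gap; linkage; low-diameter decomposition.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Given a graph $H$, an \emph{$H$-model} in a graph $G$ is a subgraph of $G$ that has $H$ as a minor. Meeting all $H$-models with few vertices is \textsc{Vertex Cover} when $H$ is an edge, and \textsc{Feedback Vertex Set} when $H$ is a triangle. For the $c$-pumpkin, which consists of $c$ parallel edges on two vertices, Joret, Paul, Sau, Saurabh, and Thomass\'e~\cite{JPSST} proved that the hitting and packing numbers of an $n$-vertex graph differ by a factor $\mc{O}(\log n)$. They ended their article by asking for a good bound on the first number in terms of the second. We study this duality for every graph $H$, planar or not.

\subsection*{Hitting and packing}
For a fixed graph $H$, consider the following two problems.\vspace{.2cm}

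\begin{center}
\begin{boxedminipage}{.85\textwidth}
\textsc{Minimum $H$-Hitting}

\begin{tabular}{ r l }
\textit{Input:} & A graph $G$.\\
\textit{Output:} & A set $X\subseteq V(G)$ that meets every $H$-model.\\
\textit{Objective:} & Minimize $|X|$.
\end{tabular}
\end{boxedminipage}
\end{center}\vspace{.1cm}

\begin{center}
\begin{boxedminipage}{.85\textwidth}
\textsc{Maximum Fractional $H$-Packing}

\begin{tabular}{ r l }
\textit{Input:} & A graph $G$.\\
\textit{Output:} & Non-negative values on the $H$-models such that the\\
& models containing any one vertex have total value $\le 1$.\\
\textit{Objective:} & Maximize the sum of the values.
\end{tabular}
\end{boxedminipage}
\end{center}\vspace{.2cm}

Write $\tau$ and $\nu^*$ for the two optima, and $\nu$ for the largest number of vertex-disjoint $H$-models. Then $\nu\le\nu^*\le\tau$, and $\tau/\nu^*$ is the integrality gap of the natural linear relaxation of the hitting problem.

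Erd\H{o}s and P\'osa~\cite{EP} proved that $\tau=\mc{O}(\nu\log(\nu+2))$ for cycles. Robertson and Seymour~\cite{RS5} showed that $\tau$ is bounded by a function of $\nu$ if and only if $H$ is planar. For planar $H$, Chekuri and Chuzhoy~\cite{CC} brought this function down to $\nu\,\mathrm{polylog}\,\nu$. Cames van Batenburg, Huynh, Joret, and Raymond~\cite{CHJR} then obtained the optimal order $\nu\log\nu$.

For non-planar $H$ the packing has to be relaxed. Thomas conjectured that it is enough to let each vertex lie in two models. Liu~\cite{Liu} proved this, also for subdivisions with prescribed sets of branch vertices. Paul, Protopapas, Thilikos, and Wiederrecht~\cite{PPTW} later gave a constructive proof for minors. These theorems imply that $\tau$ is bounded by some function of $\nu^*$, but we know of no published polynomial bound that is valid for every $H$.

We prove in Section~\ref{sec:duality} that for every graph $H$ there is a constant $c$ such that
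\begin{equation}
\label{eq:main}
\tau\;\le\; c\cdot\nu^*\cdot\log(\nu+2)
\end{equation}
in every graph $G$. So the bound of~\cite{CHJR} extends to all graphs $H$ once its linear factor $\nu$ is replaced with $\nu^*$. The logarithm still depends only on the integral packing number. In particular:
\begin{itemize}
\item every graph has a fractional packing of $H$-models of value $k$, or a set of $\mc{O}(k\log(k+1))$ vertices meeting all $H$-models;
\item the integrality gap is bounded on graphs with few disjoint $H$-models, such as the large grids on surfaces for which $\tau/\nu$ is unbounded.
\end{itemize}
We also show that the gap is $\mc{O}(\log t)$ on $K_t$-minor-free graphs. This bound and the bound $\mc{O}(k\log k)$ hold for subdivisions too, and both are tight for every $H$ that contains a cycle (Theorem~\ref{thm:main} and Proposition~\ref{prop:lower}). The bound $\mc{O}(k\log k)$ also holds for immersions (Corollary~\ref{cor:immersion}).

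\subsection*{Decompositions for linkages}
The classical way to round a fractional cut is a \emph{low-diameter decomposition}~\cite{GVY,KPR}. Given vertex weights of total $m$, one deletes $\mc{O}(m\log(m+2))$ vertices so that any two vertices that remain connected are joined, in the original graph, by a path of weight at most $1$. This does not suffice for models, because short paths chosen one at a time need not be disjoint.

Our main technical result, Theorem~\ref{thm:short}, says that disjointness costs only a constant factor. For every fixed $k$, one can delete $\mc{O}(m\log(m+2))$ vertices so that whenever $k$ pairs of vertices are still joined by \emph{disjoint} paths, the same pairs are joined in the original graph by \emph{disjoint} paths of total weight at most $1$. On $K_t$-minor-free graphs, $\mc{O}(m\log t)$ vertices suffice. Inequality~\eqref{eq:main} follows in a few lines.

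The proof uses three published theorems, which are stated in Section~\ref{sec:prelim}. It also borrows three ideas. Supplementing the weights by a bounded budget of extra weight is standard for multi-route cuts~\cite{BC}. The way we grow a tree minor comes from the excluded forest theorem~\cite{BRST}, in Diestel's proof~\cite{Die}. Choosing a linkage with the fewest edges outside a fixed subgraph is a known way to apply the unique linkage theorem; see~\cite{GST}.

\section{Preliminaries}
\label{sec:prelim}

\subsection*{Graphs and weights}
Graphs are finite, undirected and loopless, and parallel edges are allowed. A path may consist of one vertex, and ``disjoint'' means vertex-disjoint. A \emph{separation} of $G$ is a pair $(A,B)$ of vertex sets with union $V(G)$ and with no edge between $A\setminus B$ and $B\setminus A$. Its \emph{order} is $|A\cap B|$. We write $\eta(G)$ for the largest $t$ such that $K_t$ is a minor of $G$. We use $\log$ for the logarithm in base $2$.

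A \emph{weighted graph} $(G,x)$ is a graph with a function $x\colon V(G)\to\mathbb{R}_{\ge0}$. The \emph{weight} $x(S)$ of a vertex set or subgraph $S$ is the sum of $x$ over its vertices. We measure the sizes of deleted sets against
\[
\cost(G,x):=x(G)\cdot\log\bigl(2+\min\{x(G),\eta(G)\}\bigr).
\]
The following facts are immediate and will be used without mention.
\begin{itemize}
\item[(i)] $x(G)\le\cost(G,x)$.
\item[(ii)] If $G'\subseteq G$ and $x'(G')\le r\cdot x(G)$, then $\cost(G',x')\le r\cdot\cost(G,x)$ when $r\le1$, and $\cost(G',x')\le 2r^2\cdot\cost(G,x)$ when $r\ge1$.
\item[(iii)] If the graphs $G_i\subseteq G$ are disjoint, then $\sum_i\cost(G_i,x)\le\cost(G,x)$.
\end{itemize}

\subsection*{Hitting and packing}
For a family $\mc{M}$ of non-empty subsets of $V(G)$, we define $\tau(\mc M)$, $\nu(\mc M)$ and $\nu^*(\mc M)$ as in the introduction. Subgraphs are identified here with their vertex sets. By linear programming duality, there are weights $x$ with $x(G)=\nu^*(\mc M)$ and $x(S)\ge1$ for all $S\in\mc M$.

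\subsection*{Linkages}
A \emph{$k$-linkage} is a union of at most $k$ disjoint paths. Two linkages are \emph{equivalent} if their paths have the same pairs of ends. A linkage in $G$ is \emph{vital} if it contains every vertex of $G$ and is equivalent to no other linkage in $G$. We need the path-width form of the unique linkage theorem; see also~\cite[Theorem~2]{AK} for this form.

\begin{theorem}[Robertson and Seymour~\cite{RS21}]
\label{thm:vital}
For every $k$ there is an integer $w(k)$ such that every graph with a vital $k$-linkage has path-width at most $w(k)$.
\end{theorem}

Recall that path-width does not increase under taking minors, and that the complete ternary tree of depth $d$ has path-width at least $d$.

\subsection*{Confluent flows}
A \emph{flow to} a vertex set $Z$ assigns non-negative values to paths that end in $Z$. The \emph{supply} of a vertex is the total value of the paths starting there. The \emph{congestion} of the flow is the maximum, over all vertices $v$, of the total value of the paths containing $v$.

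\begin{theorem}[Chen et al.~\cite{CKL}]
\label{thm:confluent}
Suppose a graph has a flow of congestion at most $\kappa$ to a set $Z$ of $p$ vertices. Then it has $p$ disjoint trees, each containing one vertex of $Z$, that cover all vertices of positive supply and each have total supply at most $(1+\ln p)\kappa$.
\end{theorem}

\subsection*{Low-diameter decompositions}
The next statement is the padded decomposition theorem for minor-free graphs. Distances are measured in the whole graph.

\begin{theorem}[Conroy and Filtser~\cite{CF}]
\label{thm:padded}
There is a constant $c$ with the following property. Every $K_t$-minor-free graph with positive edge lengths has, for every $\Delta>0$, a random partition into sets of diameter at most $\Delta$ such that each ball of radius $r$ meets more than one set with probability at most $c\,r\log t/\Delta$.
\end{theorem}

The following lemma is the only source of a logarithm in our bounds. It combines Theorem~\ref{thm:padded} with region growing~\cite{GVY}.

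\begin{lemma}
\label{lem:ldd}
There is a constant $c$ such that every weighted graph $(G,z)$ has a set $X$ of at most $c\cdot\cost(G,z)$ vertices with the following property: any two vertices in the same component of $G\setminus X$ are joined in $G$ by a path of weight at most $1$.
\end{lemma}
\begin{proof}
Let $m:=z(G)$. We may assume $m>1$. We give two constructions, of sizes $\mc{O}(m\log(2+m))$ and $\mc{O}(m\log(2+\eta(G)))$.

For the first, put the vertices of weight more than $1/8$ in $X$ and remove them. While the remaining graph has a component of weight more than $1$, choose in it a connected set $T$ with $1/8\le z(T)\le1/4$. Let $d(v)$ be the least weight of a path from $T$ to $v$ in the remaining graph, not counting $v$. Put
\[
B_r:=\{v: d(v)+z(v)\le r\},\qquad Z_r:=\{v:d(v)\le r<d(v)+z(v)\},
\]
and $f(r):=z(B_r\cup Z_r)$. Then $1/8\le f(r)\le m$ for $r\ge0$. Divide $[0,1/4]$ into $N:=\lceil\log 8m\rceil$ equal intervals. One of them, say $[s,s']$, has $f(s')\le2f(s)$. Since $\int_s^{s'}|Z_r|\,dr\le f(s')$, some $r\in[s,s']$ has $|Z_r|\le8Nf(r)$. Add $Z_r$ to $X$ and remove $B_r\cup Z_r$. The set $Z_r$ separates $B_r$ from the rest, and any two vertices of $B_r$ are joined by a path of weight at most $3/4$. In total $|X|\le8m+8Nm$.

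For the second, we may assume that $G$ is simple and, by at most doubling $m$, that $z$ is positive. Subdivide each edge $uv$ once, giving length $z(u)/2$ to the half at $u$ and $z(v)/2$ to the half at $v$. Apply Theorem~\ref{thm:padded} with $t:=\max\{4,\eta(G)+1\}$ and $\Delta:=1/2$. Put $v$ in $X$ if $z(v)>1/2$ or if the ball of radius $z(v)/2$ around $v$ meets more than one set. The expected size of $X$ is $\mc{O}(m\log t)$. The balls of adjacent vertices intersect, so each component of $G\setminus X$ lies in one set. Two of its vertices $u,v$ are therefore joined by a path of weight at most $1/2+z(u)/2+z(v)/2\le1$.
\end{proof}

\section{A decomposition into linked sets}
\label{sec:linked}

Let $(G,x)$ be a weighted graph. A set $U\subseteq V(G)$ is \emph{$(j,\varepsilon)$-linked in $G$} if, for all $A,B\subseteq U$ of weight at least $\varepsilon$ each, $G$ has $j$ disjoint paths from $A$ to $B$ of total weight at most $\varepsilon$. This property is inherited by subsets of $U$. In this section we show that deleting $\mc{O}(\cost(G,x))$ vertices leaves only $(j,\varepsilon)$-linked components.

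\subsection*{Overview of the proof}
We use induction on $j$. Suppose that $U$ is $(j,\sigma)$-linked, with $\sigma$ much smaller than $\varepsilon$. If two subsets of $U$ are not joined by $j+1$ light paths, duality gives a certificate that we call a layering. We repeatedly choose a certificate that cuts off as little weight as possible, add a bounded amount of extra weight for it, and finally apply Lemma~\ref{lem:ldd} once. Because of the minimal choice, every bad pair that survives in a component has lost one of its $j$ light paths to the outside. A second use of the induction hypothesis, inside each component, then separates all these pairs.

\subsection*{Layerings}
A \emph{layering} $I$ of \emph{height} $h$ assigns to each vertex $v$ of $G$ a non-empty closed interval $I_v\subseteq[0,h]$, so that adjacent vertices get intersecting intervals. The \emph{excess} of $I$ on a vertex set or subgraph $S$ is
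\[
\exc(I,S):=\sum_{v\in S}\max\{0,|I_v|-x(v)\},
\]
where $|I_v|$ is the length of $I_v$. We put $\exc(I):=\exc(I,G)$. The union of the intervals along a path is an interval. Hence, if a path $P$ has a vertex whose interval meets $[0,s]$ and a vertex whose interval meets $[s',h]$, then
\begin{equation}
\label{eq:cross}
\exc(I,P)\ge s'-s-x(P).
\end{equation}

To \emph{clamp} an interval to $[s,s']$ is to take its image under the map $r\mapsto\min\{s',\max\{s,r\}\}$. Clamping all intervals of $I$ to $[s,s']$ and subtracting $s$ gives a layering $I[s,s']$ of height $s'-s$. For $0\le s\le h$ we have
\begin{equation}
\label{eq:split}
\exc(I[0,s])+\exc(I[s,h])\le\exc(I),
\end{equation}
because $\max\{0,a-c\}+\max\{0,b-c\}\le\max\{0,a+b-c\}$ for $a,b,c\ge0$.

\begin{lemma}
\label{lem:dual}
Let $A,B\subseteq V(G)$, and suppose that $G$ has no $j+1$ disjoint paths from $A$ to $B$ of total weight at most $(j+1)\lambda$. Then $G$ has a layering $J$ of height $\lambda$ with $\exc(J)\le j\lambda$, such that $0\in J_v$ for all $v\in A$ and $\lambda\in J_v$ for all $v\in B$.
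\end{lemma}
\begin{proof}
Consider the linear program that maximizes $\sum_P f_P(\lambda-x(P))$ over non-negative values $f_P$ on the paths from $A$ to $B$, subject to $\sum_{P\ni v}f_P\le1$ for each vertex $v$. This is a minimum cost flow problem with integer capacities, so a family of disjoint paths attains the optimum. At most $j$ paths of such a family have weight at most $\lambda$, so the optimum is at most $j\lambda$. By duality there are weights $y$ with $y(G)\le j\lambda$ and $(x+y)(P)\ge\lambda$ for every path $P$ from $A$ to $B$.

Let $d(v)$ be the least $(x+y)$-weight of a path from $A$ to $v$, not counting $v$. Let $J_v$ be $[d(v),d(v)+x(v)+y(v)]$ clamped to $[0,\lambda]$, with $J_v=\{\lambda\}$ if no such path exists. This layering has the required properties.
\end{proof}

\subsection*{Minimal caps}
Fix $j\ge1$ and $\varepsilon>0$, and put
\[
\lambda:=\frac{\varepsilon}{j+1},\qquad h:=\frac{\lambda}{4},\qquad\sigma:=\frac{\lambda}{20}.
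\]
For the next three lemmas, $U$ is a set that is $(j,\sigma)$-linked in $G$ and whose vertices have weight at most $\sigma$ each. A \emph{bad pair} consists of sets $A,B\subseteq U$, of weight at least $\varepsilon$ each, such that $G$ has no $j+1$ disjoint paths from $A$ to $B$ of total weight at most $\varepsilon$.

Let $W\subseteq U$. A \emph{cap} of $W$ is a layering $I$ of $G$, of height $h$ and excess at most $jh+\sigma$, whose \emph{top} $\{v\in W:h\in I_v\}$ has weight at least $\varepsilon$. Its \emph{support} is $\{v\in W:I_v\ne\{0\}\}$. A cap of $W$ is \emph{minimal} if its support has the least weight among all caps of $W$.

\begin{lemma}
\label{lem:caps}
Let $(A,B)$ be a bad pair with $A,B\subseteq W$, and let $J$ be the layering given by Lemma~\ref{lem:dual}. Then each of
\[
S_A:=\{v\in W:\min J_v<h\},\qquad S_B:=\{v\in W:\max J_v>\lambda-h\}
\]
is the support of a cap of $W$.
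\end{lemma}
\begin{proof}
There are $j$ disjoint paths from $A$ to $B$ of total weight at most $\sigma$. By~\eqref{eq:cross}, they give $\exc(J[0,\lambda-h])\ge j(\lambda-h)-\sigma$. By~\eqref{eq:split}, the layering $J[\lambda-h,\lambda]$ has excess at most $jh+\sigma$. Its top contains $B$ and its support is $S_B$. For $S_A$, apply the same argument after reflecting $[0,\lambda]$.
\end{proof}

The next lemma is the heart of this section. Call a set $K\subseteq U$ \emph{resolved} if no bad pair $(A,B)$ with $A,B\subseteq K$ is joined in $G[K]$ by $j$ disjoint paths of total weight at most $\sigma$.

\begin{lemma}
\label{lem:key}
Let $I$ be a minimal cap of $W$, and let $K\subseteq W$ be such that $I_v\subseteq[3h/4,h]$ for all $v\in K$. Then $K$ is resolved.
\end{lemma}
\begin{proof}
Let $(A,B)$ be a bad pair with $A,B\subseteq K$. Take $J$, $S_A$ and $S_B$ from Lemma~\ref{lem:caps}, and let $S$ be the support of $I$. Note that $K\subseteq S$.

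\begin{claimN}
\label{cl:outside}
The sets $A':=S_A\setminus S$ and $B':=S_B\setminus S$ have weight at least $\sigma$ each.
\end{claimN}
\begin{proof}
A vertex $v\in A\cap S_B$ has $|J_v|>3\lambda/4$, so it contributes at least $\lambda/2$ to $\exc(J)$. There are thus at most $2j$ such vertices. Minimality gives $x(S_B)\ge x(S)$, and hence
\[
x(S_B\setminus S)\ge x(S\setminus S_B)\ge x(A\setminus S_B)\ge\varepsilon-2j\sigma\ge\sigma.
\]
The argument for $A'$ is symmetric.
\end{proof}

Since $U$ is $(j,\sigma)$-linked, Claim~\ref{cl:outside} provides $j$ disjoint paths from $A'$ to $B'$ in $G$, of total weight at most $\sigma$.

\begin{claimN}
\label{cl:avoid}
One of these paths avoids $K$.
\end{claimN}
\begin{proof}
The ends of these paths lie in $W\setminus S$, so their intervals in $I$ equal $\{0\}$. Suppose one of the paths contains a vertex $v\in K$. Deleting $v$ leaves two subpaths. Each contains an end of the path, and also a neighbor of $v$, whose interval meets $[3h/4,h]$. If all $j$ paths met $K$, then~\eqref{eq:cross} applied to these $2j$ subpaths would give
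\[
\exc(I)\ge 3jh/2-\sigma>jh+\sigma,
\]
which is impossible for a cap.
\end{proof}

Let $Q$ be the path given by Claim~\ref{cl:avoid}. It goes from $S_A$ to $S_B$, so $\exc(J,Q)\ge\lambda-2h-\sigma$. Suppose that $G[K]$ has $j$ disjoint paths from $A$ to $B$ of total weight at most $\sigma$. They are disjoint from $Q$, and so
\[
\exc(J)\ge(j\lambda-\sigma)+(\lambda-2h-\sigma)>j\lambda.
\]
This contradicts the choice of $J$.
\end{proof}

\begin{lemma}
\label{lem:resolve}
There is a set $X\subseteq U$ of at most $c\cdot\cost(G[U],x)$ vertices, where $c$ depends only on $j$ and $\varepsilon$, such that every component of $G[U]\setminus X$ is resolved.
\end{lemma}
\begin{proof}
Put $W_1:=U$. As long as $W_i$ contains a bad pair, it has a cap by Lemma~\ref{lem:caps}. Choose a minimal cap $I^i$ of $W_i$, let $T_i$ be its top, and put $W_{i+1}:=W_i\setminus T_i$. Each top has weight at least $\varepsilon$, so there are at most $x(U)/\varepsilon$ steps. Define
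\[
y(v):=\sum_i\max\{0,|I^i_v|-x(v)\}.
\]
Since $jh+\sigma\le\varepsilon$, we have $y(U)\le x(U)$. Let $X$ be obtained by applying Lemma~\ref{lem:ldd} to $G[U]$ with weights $4(x+y)/h$. Its size is as required.

Let $K$ be the vertex set of a component of $G[U]\setminus X$. If $K$ meets no top $T_i$, then it contains no bad pair and is resolved. Otherwise let $i$ be least such that $K$ contains a vertex $u\in T_i$. Then $K\subseteq W_i$. Every $v\in K$ is joined to $u$ by a path of $(x+y)$-weight at most $h/4$. The union of the intervals of $I^i$ along this path is an interval of length at most $h/4$ that contains $h$. Hence $I^i_v\subseteq[3h/4,h]$ for all $v\in K$, and Lemma~\ref{lem:key} applies.
\end{proof}

\subsection*{The decomposition}
We can now carry out the induction.

\begin{theorem}
\label{thm:linked}
For all $j\ge1$ and $\varepsilon>0$ there is a constant $c$ with the following property. Every weighted graph $(G,x)$ has a set $X$ of at most $c\cdot\cost(G,x)$ vertices such that the vertex set of each component of $G\setminus X$ is $(j,\varepsilon)$-linked in $G$.
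\end{theorem}
\begin{proof}
For $j=1$, apply Lemma~\ref{lem:ldd} to the weights $x/\varepsilon$. Suppose that the theorem holds for $j$ and all values of the second parameter. We prove it for $(j+1,\varepsilon)$, with $\sigma$ as above, by deleting vertices in three rounds.

First delete the set given by the induction hypothesis for $(j,\sigma)$, together with the at most $x(G)/\sigma$ vertices of weight more than $\sigma$. The vertex set $U$ of each remaining component satisfies the assumptions of Lemma~\ref{lem:resolve}. Second, delete from each such $U$ the set given by that lemma. Third, for each resulting component $G[K]$, delete the set given by the induction hypothesis for $(j,\sigma)$ applied to the graph $G[K]$. Each round deletes $\mc{O}(\cost(G,x))$ vertices.

A final component is $(j,\sigma)$-linked in $G[K]$ for some resolved set $K$. As $\sigma\le\varepsilon$, it contains no bad pair. This means that it is $(j+1,\varepsilon)$-linked in $G$.
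\end{proof}

\section{A duality theorem for hitting and packing models}
\label{sec:duality}

Theorem~\ref{thm:linked} provides light paths between sets, but it gives no control over which end is joined to which. In this section we use those paths to shorten a linkage while keeping its pairs of ends. Section~\ref{sec:trees} finds a large tree with many heavy parts. Section~\ref{sec:reroute} shows that a linkage can be rerouted to miss one of these parts. We iterate this in Section~\ref{sec:shorten} and derive the bounds on hitting sets in Section~\ref{sec:consequences}.

A probability measure $\mu$ on the vertices of a graph $\Gamma$ is \emph{$p$-unbreakable} if every separation $(A,B)$ of order at most $p$ has $\mu(A)\le1/4$ or $\mu(B)\le1/4$.

\subsection{Trees with heavy branch sets}
\label{sec:trees}

The first half of the next proof follows Diestel's argument~\cite{Die}.

\begin{lemma}
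\label{lem:tree}
Let $F$ be a tree with $p$ vertices, and let $\mu$ be a $p$-unbreakable measure on $\Gamma$. Then $\Gamma$ contains disjoint trees $T_f$, $f\in V(F)$, such that
\begin{itemize}
\item[(i)] some edge joins $T_f$ to $T_g$ whenever $fg\in E(F)$; and
\item[(ii)] at least $p/(4(1+\ln p))$ of these trees have measure at least $1/(4p)$.
\end{itemize}
\end{lemma}
\begin{proof}
Call a separation $(A,B)$ \emph{small} if $\mu(A)\le1/4$. Write $(A,B)\le(A',B')$ if $A\subseteq A'$ and $B\supseteq B'$. Number the vertices of $F$ as $f_1,\dots,f_p$ so that each one after the first has exactly one earlier neighbor.

We construct, for $i=0,\dots,p$, a separation $(A,B)$ of order $i$ that is maximal among the small separations of order at most $i$. We also construct disjoint connected sets $D_1,\dots,D_i\subseteq A$, each containing exactly one vertex of $A\cap B$, such that $D_r$ and $D_s$ are adjacent whenever $f_rf_s\in E(F)$. For $i=0$ such a separation exists because $(\emptyset,V(\Gamma))$ is small.

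Suppose this is done for some $i<p$. If $i=0$, choose any $u\in B\setminus A$. Otherwise let $f_r$ be the earlier neighbor of $f_{i+1}$, and let $z$ be the vertex of $D_r$ in $A\cap B$. Then $z$ has a neighbor $u\in B\setminus A$, as otherwise $(A,B\setminus\{z\})$ would contradict maximality. The separation $(A\cup\{u\},B)$ has order $i+1$, and it is small because $\mu(B)\ge3/4$. Let $(A',B')\ge(A\cup\{u\},B)$ be maximal among the small separations of order at most $i+1$.

We claim that $\Gamma[B\cap A']$ has $i+1$ disjoint paths from $(A\cap B)\cup\{u\}$ to $A'\cap B'$. If not, Menger's theorem gives a separation $(C,D)$ of this graph, of order at most $i$, with $(A\cap B)\cup\{u\}\subseteq C$ and $A'\cap B'\subseteq D$. Then $(A\cup C,B'\cup D)$ is a separation of $\Gamma$ of the same order. It is small since $A\cup C\subseteq A'$, and it is strictly larger than $(A,B)$ since $u\in C$. This contradiction proves the claim. Add to each $D_s$ the path that starts in it, and let $D_{i+1}$ be the vertex set of the path that starts at $u$. Together with $(A',B')$, this completes the step.

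Now let $(A,B)$ be the separation for $i=p$, and put $Z:=A\cap B$. For $Y\subseteq B$, let $R_Y$ be the set of vertices that can reach $Z\setminus Y$ in $\Gamma[B]\setminus Y$. If $|Y|<p$, then $(A\cup Y\cup R_Y,\,B\setminus R_Y)$ is a separation of order $|Y|$ that is strictly larger than $(A,B)$. It is therefore not small. Hence $\mu(B\setminus R_Y)\le1/4$, and so $\mu(R_Y)\ge1/2$. Consequently
\[
|Y|/p+\mu(R_Y)\ge1/2\qquad\text{for all }Y\subseteq B.
\]
By the max-flow min-cut theorem, $\Gamma[B]$ has a flow to $Z$ of total value at least $1/2$ and congestion at most $1/p$, in which each vertex $v$ has supply at most $\mu(v)$.

Theorem~\ref{thm:confluent} distributes this supply among $p$ disjoint trees in $\Gamma[B]$, one for each vertex of $Z$, with at most $(1+\ln p)/p$ in each. The trees with supply less than $1/(4p)$ carry less than $1/4$ in total. So at least $p/(4(1+\ln p))$ trees have measure at least $1/(4p)$. Let $T_{f_i}$ be the union of a spanning tree of $\Gamma[D_i]$ and the tree that contains the vertex of $D_i\cap Z$.
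\end{proof}

\subsection{Rerouting along a tree}
\label{sec:reroute}

\begin{lemma}
\label{lem:reroute}
For every $k$ there is an integer $p$ with the following property. If $\mu$ is a $p$-unbreakable measure on a graph $\Gamma$, then every $k$-linkage in $\Gamma$ is equivalent to a linkage $L$ in $\Gamma$ with $\mu(V(L))\le1-1/(4p)$.
\end{lemma}
\begin{proof}
Put $d:=w(k)+1$ and $b:=\max\{k+1,3\}$. Let $F$ be the complete $\Delta$-ary tree of depth $d$, and let $p$ be its number of vertices. Since $\Delta^d\le p\le2\Delta^d$, we can choose $\Delta\ge b$ so large that
\begin{equation}
\label{eq:Delta}
(db+2)\Delta^{d-1}<\frac{p}{4(1+\ln p)}.
\end{equation}
Take the trees $T_f$ of Lemma~\ref{lem:tree}, and join them into a single tree $T$ by adding one edge of $\Gamma$ for each edge of $F$. Among the linkages in $\Gamma$ equivalent to the given one, let $L$ have the fewest edges outside $T$.

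\begin{claimN}
\label{cl:unique}
No other linkage in $L\cup T$ is equivalent to $L$.
\end{claimN}
\begin{proof}
Let $L'\subseteq L\cup T$ be equivalent to $L$. By the choice of $L$, the two linkages have the same edges outside $T$. Every vertex has degrees of the same parity in $L$ and in $L'$. So the symmetric difference of their edge sets forms a subgraph of the tree $T$ with all degrees even, and must be empty.
\end{proof}

Say that a vertex $f$ of $F$ is \emph{touched} if $T_f$ meets $L$. A leaf of $F$ is \emph{full} if it is touched, and an internal vertex is \emph{full} if it has at least $b$ full children.

\begin{claimN}
\label{cl:full}
Every full vertex is touched, and the root of $F$ is not full.
\end{claimN}
\begin{proof}
We prove the first statement by induction on the height. Suppose that $f$ has $k+1$ touched children but is not touched. Follow $T$ from $T_f$ into the tree of each of these children, up to a first vertex of $L$. Two of the $k+1$ vertices reached lie on the same path of $L$. The path between them in $T$ passes through $T_f$ and has no internal vertex in $L$. Using it as a shortcut contradicts Claim~\ref{cl:unique}.

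Suppose that the root is full. Then $F$ contains a complete ternary tree $F'$ of depth $d$ whose vertices are all touched. Consider the union of $L$, the trees $T_f$ with $f\in V(F')$, and the edges of $T$ between these trees. For each such $f$, contract every component of $T_f\setminus V(L)$ into one of its neighbors in $T_f$. Let $\Gamma^*$ be the simple graph that results. It has vertex set $V(L)$, and the sets $V(T_f)\cap V(L)$ show that it has $F'$ as a minor.

Each vertex $v$ of $\Gamma^*$ stands for a connected set of $L\cup T$ that meets $L$ only in $v$. A linkage in $\Gamma^*$ equivalent to $L$ lifts to an equivalent linkage in $L\cup T$ that visits the corresponding sets in the same order. By Claim~\ref{cl:unique} the lift is $L$, so the linkage in $\Gamma^*$ was $L$ too. Thus $L$ is vital in $\Gamma^*$. But $\Gamma^*$ has path-width at least $d>w(k)$, contrary to Theorem~\ref{thm:vital}.
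\end{proof}

A vertex of height $i$ that is not full has at most $ib\Delta^{i-1}$ touched leaves below it. Indeed, its full children account for at most $b\Delta^{i-1}$ leaves, and by induction its other children account for at most $\Delta\cdot(i-1)b\Delta^{i-2}$ touched leaves. The tree $F$ has at most $2\Delta^{d-1}$ internal vertices. So by Claim~\ref{cl:full}, at most $(db+2)\Delta^{d-1}$ vertices of $F$ are touched. By~\eqref{eq:Delta} and Lemma~\ref{lem:tree}(ii), $L$ misses a tree $T_f$ of measure at least $1/(4p)$.
\end{proof}

\subsection{Short linkages}
\label{sec:shorten}

We first shorten linkages by a fixed factor, at a single scale.

\begin{lemma}
\label{lem:step}
For every $k$ there are constants $a\in(0,1/2)$ and $c$ with the following property. Every weighted graph $(G,x)$ has a set $X$ of at most $c\cdot\cost(G,x)$ vertices such that each $k$-linkage $L$ in $G\setminus X$ with $1\le x(L)\le2$ is equivalent to a linkage in $G$ of weight at most $(1-a)\,x(L)$.
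\end{lemma}
\begin{proof}
Take $p$ from Lemma~\ref{lem:reroute} and put $a:=1/(16kp)$. Let $X$ consist of the set given by Theorem~\ref{thm:linked} for $(p+1,a^3)$, together with all vertices of weight more than $a$.

Let $L$ be as in the statement. One of its paths $P$ has $x(P)\ge1/k=16pa$. Partition $V(P)$ into subpaths, called \emph{segments}, each of weight between $a$ and $3a$. There are at most $2/a$ segments, and they all lie in one component of $G\setminus X$. So any two of them are joined in $G$ by $p+1$ disjoint paths of total weight at most $a^3$. Let $\Gamma$ be the union of $L$ and one such family of paths for each pair of segments. Then
\[
x(\Gamma)\le x(L)+\tfrac12(2/a)^2a^3=x(L)+2a.
\]

Define $\mu(S):=x(S\cap V(P))/x(P)$ for $S\subseteq V(\Gamma)$. We claim that $\mu$ is $p$-unbreakable. Let $(A,B)$ be a separation of $\Gamma$ of order at most $p$. The segments that meet $A\cap B$ have total weight at most $3pa<x(P)/4$. If both $\mu(A)$ and $\mu(B)$ exceeded $1/4$, each of $A\setminus B$ and $B\setminus A$ would contain a whole segment. This is impossible, because these two segments are joined in $\Gamma$ by $p+1$ disjoint paths.

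By Lemma~\ref{lem:reroute}, some linkage in $\Gamma$ equivalent to $L$ misses a set of weight at least $x(P)/(4p)\ge4a$. Its weight is at most $x(L)-2a\le(1-a)\,x(L)$.
\end{proof}

Applying this lemma at all scales costs only a geometric series.

\begin{theorem}
\label{thm:short}
For every $k$ there is a constant $c$ with the following property. Every weighted graph $(G,x)$ has a set $X$ of vertices with
\[
|X|\le c\cdot x(G)\cdot\log\bigl(2+\min\{x(G),\eta(G)\}\bigr)
\]
such that every $k$-linkage in $G\setminus X$ is equivalent to a linkage in $G$ of weight at most $1$.
\end{theorem}
\begin{proof}
Take $a$ and $c'$ from Lemma~\ref{lem:step}. Put $s_i:=(1-a)^{-i}$, and choose $r\ge0$ with $s_r\ge x(G)$. Let $G_0:=G$. For $0\le i<r$, let $X_i$ be the set given by Lemma~\ref{lem:step} for $(G_i,x/s_i)$, and put $G_{i+1}:=G_i\setminus X_i$. The union $X$ of the sets $X_i$ satisfies
\[
|X|\le c'\sum_{i\ge0}\frac{\cost(G,x)}{s_i}=\frac{c'}{a}\cdot\cost(G,x).
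\]

Every $k$-linkage $L$ in $G_{i+1}$ of weight at most $s_{i+1}$ is equivalent to a linkage in $G_i$ of weight at most $s_i$. This is trivial if $x(L)\le s_i$. Otherwise $1\le x(L)/s_i\le2$, and the choice of $X_i$ gives an equivalent linkage in $G_i$ of weight at most $(1-a)s_{i+1}=s_i$. A linkage in $G\setminus X=G_r$ has weight at most $s_r$. After $r$ such replacements we obtain an equivalent linkage in $G$ of weight at most $s_0=1$.
\end{proof}

\subsection{Consequences for hitting and packing}
\label{sec:consequences}

A family $\mc M$ of non-empty subsets of $V(G)$ is \emph{$k$-reroutable} if each member of $\mc M$ contains the vertex set of a $k$-linkage $L$ with the following property: the vertex set of every linkage in $G$ equivalent to $L$ contains a member of $\mc M$.

\begin{lemma}
\label{lem:general}
For every $k$ there is a constant $c$ such that every $k$-reroutable family $\mc M$ in a graph $G$ satisfies
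\[
\tau(\mc M)\le c\cdot\nu^*(\mc M)\cdot\log\bigl(2+\min\{\nu^*(\mc M),\eta(G)\}\bigr).
\]
\end{lemma}
\begin{proof}
Choose weights $x$ with $x(G)=2\nu^*(\mc M)$ and $x(S)\ge2$ for all $S\in\mc M$. Let $X$ be given by Theorem~\ref{thm:short}. If $X$ missed a member of $\mc M$, then the linkage of that member would be equivalent to a linkage of weight at most $1$. The latter contains a member of $\mc M$, a contradiction.
\end{proof}

\begin{theorem}
\label{thm:main}
For every non-empty finite family $\mc F$ of non-empty graphs there is a constant $c$ such that the following holds for every graph $G$.
\begin{itemize}
\item[(a)] For the family of all $H$-models in $G$ with $H\in\mc F$,
\[
\tau\le c\cdot\nu^*\cdot\log\bigl(2+\min\{\nu,\eta(G)\}\bigr).
\]
\item[(b)] For the family of all subdivisions in $G$ of graphs in $\mc F$,
\[
\tau\le c\cdot\nu^*\cdot\log\bigl(2+\min\{\nu^*,\eta(G)\}\bigr).
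\]
This remains true if each branch vertex is required to lie in a prescribed subset of $V(G)$.
\end{itemize}
\end{theorem}
\begin{proof}
(b) Given a subdivision of $H$, let $L$ consist of its branch vertices, as one-vertex paths, and of the non-empty interiors of the paths that represent the edges of $H$. Then $L$ has at most $|V(H)|+|E(H)|$ paths. The remaining edges of the subdivision join ends of paths of $L$. Adding these edges to any linkage equivalent to $L$ gives a subdivision of $H$ with the same branch vertices. So the family is $k$-reroutable for some $k$ depending only on $\mc F$, and Lemma~\ref{lem:general} applies.

(a) Every $H$-model contains one that consists of a tree for each vertex of $H$ and a connecting edge for each edge of $H$, where every leaf of a non-trivial tree is an end of a connecting edge. Mark the ends of the connecting edges, the vertices of degree at least $3$ in the trees, and the one-vertex trees. At most $|V(H)|+4|E(H)|$ vertices are marked. The model is a subdivision of a graph on the marked vertices, whose size is bounded in terms of $H$ and which has $H$ as a minor. As in (b), the family of models is $k$-reroutable for some $k$ depending only on $\mc F$, so Lemma~\ref{lem:general} gives $\tau=\mc{O}(\nu^*\log(2+\eta(G)))$.

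Choose $t$ such that $K_t$ has a member of $\mc F$ as a minor. A $K_{(\nu+1)t}$-minor in $G$ would give $\nu+1$ disjoint models. Hence $\eta(G)<(\nu+1)t$, and so $\log(2+\eta(G))=\mc{O}(\log(2+\nu))$.
\end{proof}

An \emph{immersion} of $H$ in $G$ maps the vertices of $H$ to distinct vertices of $G$, and the edges of $H$ to edge-disjoint paths between the images of their ends. Here one hits with edges, and a fractional packing gives total value at most $1$ to each edge.

\begin{corollary}
\label{cor:immersion}
For every graph $H$ with at least one edge, the immersions of $H$ in any graph $G$ satisfy $\tau=\mc{O}(\nu^*\log(2+\nu^*))$.
\end{corollary}
\begin{proof}
The paths of an immersion form a linkage with $|E(H)|$ paths in the line graph of $G$. An equivalent linkage gives edge-disjoint connected subgraphs of $G$, each containing the first and the last edge of the corresponding path. These subgraphs contain an immersion of $H$. So Lemma~\ref{lem:general} applies in the line graph.
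\end{proof}

Finally, the usual graphs of large girth show that the logarithm is needed.

\begin{proposition}
\label{prop:lower}
Suppose that every graph in $\mc F$ contains a cycle. Then there are $n$-vertex graphs, for arbitrarily large $n$, with $\tau>n/4$ and $\nu^*=\mc{O}(n/\log n)$, both for models and for subdivisions.
\end{proposition}
\begin{proof}
By Mader's theorem~\cite{Mader}, there is an integer $d\ge2$ such that every simple graph of average degree at least $d$ contains a subdivision of a member of $\mc F$. Erd\H{o}s and Sachs~\cite{ES} showed that there are arbitrarily large $2d$-regular graphs with $n$ vertices and girth $g=\Omega(\log n)$. Deleting at most $n/4$ vertices from such a graph leaves at least $dn/2$ edges, so $\tau>n/4$. Every model has at least $g$ vertices, so $\nu^*\le n/g$.
\end{proof}

Since $\nu$, $\nu^*$ and $\eta(G)$ are at most $n$, these graphs attain the bounds of Theorem~\ref{thm:main} up to a constant factor. They have no $K_{n+1}$-minor, so the gap $\mc{O}(\log t)$ on $K_t$-minor-free graphs is tight as well.

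\section{Concluding remarks}
\label{sec:concl}

We have shown that the integrality gap of hitting $H$-models is at most logarithmic in the number of disjoint models, for every $H$. The logarithm entered only through Lemma~\ref{lem:ldd}. The same proof therefore gives a constant gap on any class, closed under taking induced subgraphs, in which that lemma holds with $\mc{O}(z(G))$ deleted vertices.

The algorithm of~\cite{JPSST} is driven by the existence of small pumpkin models. Theorem~\ref{thm:main} has a consequence of the same kind for all graphs $H$. If every model has at least $g$ vertices, then $\nu^*\le n/g$. Hence an $n$-vertex graph with hitting number $\tau\ge1$ contains an $H$-model with $\mc{O}((n/\tau)\log(\tau+2))$ vertices. The same holds for subdivisions.

Our packings are fractional, and the proof does not make them half-integral. It would be very interesting to know whether the theorem of Liu~\cite{Liu} holds with the bound $\mc{O}(k\log k)$. One may also ask whether~\eqref{eq:main} can be sharpened to $\tau=\mc{O}(\nu^*+\nu\log(\nu+2))$.

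We make no algorithmic claim, since we have not shown how to find bad pairs and minimal caps efficiently. The constants depend on Theorem~\ref{thm:vital} and are very large. The argument also relies on all vertices having the same deletion cost. The extra weight $y$ in Lemma~\ref{lem:resolve} is small in total, but with arbitrary costs it could lie on expensive vertices.

\end{document}
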